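\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem*{main}{Theorem}

\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}

\newcommand\sss{\subsubsection}
\newcommand\Ql{\overline{\mathbb{Q}}_\ell}
\newcommand\HH{\mathbb{H}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cS{\mathcal{S}}
\newcommand\cX{\mathcal{X}}
\newcommand\bK{\mathbf{K}}
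\newcommand\frA{\mathfrak{A}}
\newcommand\frB{\mathfrak{B}}
\newcommand\frg{\mathfrak{g}}
\newcommand\frh{\mathfrak{h}}
\newcommand\frl{\mathfrak{l}}
\newcommand\fm{\mathfrak{m}}
\newcommand\frn{\mathfrak{n}}
\newcommand\frp{\mathfrak{p}}
\newcommand\frt{\mathfrak{t}}
\newcommand\frz{\mathfrak{z}}
\newcommand\La{\Lambda}
\newcommand\la{\lambda}
\newcommand\Ga{\Gamma}
\newcommand\wh{\widehat}
\newcommand\wt{\widetilde}
\newcommand\lr[1]{(\!(#1)\!)}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Av{Av}
\DeclareMathOperator\CS{CS}
\DeclareMathOperator\OS{OS}
\DeclareMathOperator\Orb{Orb}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\res{res}
\DeclareMathOperator\FT{FT}
\DeclareMathOperator\Fr{Fr}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\val{val}
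\DeclareMathOperator\vol{vol}
\DeclareMathOperator\inv{inv}
\DeclareMathOperator\Stab{Stab}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\colim{colim}

\title[Character sheaves on loop Lie algebras]{Character sheaves on loop Lie algebras: classification and constructibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we classify the equivariant sheaves on a loop Lie algebra that are supported on one fiber of the characteristic polynomial map, in terms of degenerate double affine Hecke algebras. Their Fourier transforms are canonical extensions of the character sheaves of Ng\^o and Yun from the compact locus to the whole loop Lie algebra. We show that simple character sheaves of any depth are constructible on the regular semisimple locus and have local character expansions, and that Fourier transforms of regular semisimple orbital integrals are linear combinations of their Frobenius traces.
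\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

On the Lie algebra of a reductive group over an algebraically closed field $k$, the character sheaves of Lusztig \cite{L-Fourier} and Mirkovi\'c \cite{Mi} are defined by a support condition: their Fourier transforms live on one fiber of the characteristic polynomial map $\chi$. The generalized Springer correspondence classifies them. Over a finite field, their Frobenius traces compute the Fourier transforms of adjoint orbits.

Over a local field, Fourier transforms of orbital integrals describe irreducible characters near every semisimple element \cite{HC}. To geometrize them one needs sheaves on the loop Lie algebra $L\frg$ of a reductive group $G$ over $F=k\lr{t}$. Ng\^o and Yun \cite{NY} have proposed such a theory. They regard single orbits as too thin, and replace them by polar subsets $Z_{(M,\la)}$, where $M$ is a twisted Levi subgroup and $\la$ is central in its Lie algebra. For each polar-cuspidal datum $\xi$ refining $(M,\la)$ they write down a complex $\cS_\xi$, and they define the block $\CS_\xi$ as the category it generates. They announce a descent to $M$ and a block decomposition. They also expect that each block is a category of modules over a double affine Hecke algebra, and that $\cS_\xi$ is constructible when $M$ is an elliptic torus \cite[\S3.7.1, \S3.7.4]{NY}.

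In this article we prove these statements. We also show that the definition by a support condition works on $L\frg$ with no thickening, once supports are understood as for distributions.

\begin{main}
Assume that $G$ splits over a tame extension of $F$ and that the characteristic $p>0$ of $k$ does not divide the order of the Weyl group. For a polar datum $(M,\la)$, the following categories are equivalent:
\begin{enumerate}
\item[(a)] equivariant sheaves supported on the fiber of $\chi$ through $\la$;
\item[(b)] equivariant sheaves that are supported on compact elements and are Fourier transforms of sheaves supported on $Z_{(M,\la)}$;
\item[(c)] the sum of the blocks $\CS_\xi$, over the classes of data $\xi$ refining $(M,\la)$;
\item[(d)] the sum over these $\xi$ of the categories of torsion dg modules over explicit degenerate double affine Hecke algebras $\HH_\xi$.
\end{enumerate}
The categories \textup{(b)} and \textup{(c)} are equal. The functor from \textup{(a)} to \textup{(b)} is the Fourier transform followed by restriction to compact elements.
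\end{main}

This combines Theorems \ref{th:blocks}, \ref{th:support} and \ref{th:orbital}. Every fiber of $\chi$ occurs in (a) after scaling by a power of $t$.

In Section 4 we draw consequences. The categories (a) and (b) are closed under limits, and this yields an analog of Howe's finiteness theorem (Theorem \ref{th:adm}). All simple character sheaves, elliptic or not, are then constructible on the regular semisimple locus (Corollary \ref{c:constr}). Near any semisimple element they are built from generalized affine Springer sheaves of its centralizer (Theorem \ref{th:lce}). The Frobenius traces of the toral ones are Fourier transforms of $\kappa$-orbital integrals, at every regular semisimple element (Theorem \ref{th:trace}). We do not address the perversity conjecture \cite[Conjecture 3.7.3]{NY}.

The closest earlier results are in depth zero. For the affine Grothendieck--Springer sheaf, finiteness over the affine Weyl group and constructibility of coinvariants are known \cite{Yun, BV, BKV2}. The theorem of Yun behind them uses the Hitchin fibration, whereas our argument is local. He, Heleodoro and Zhu \cite{HHZ} have recently decomposed tame character sheaves on the unit Newton stratum of a loop group into blocks, and classified the simple objects by twisted group algebras. The corresponding part of Theorem \ref{th:blocks} is the Lie algebra counterpart of their result. Its derived form follows Rider and Russell \cite{RR1, RR2}, and related convolution algebras appear in \cite{Va, LY, Liu}.

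Several of our arguments are adapted from $p$-adic harmonic analysis. Theorems \ref{th:support} and \ref{th:orbital} are sheaf-theoretic forms of the homogeneity theorems of Waldspurger \cite{Wa}, DeBacker \cite{De} and Kim--Murnaghan \cite{KM}. Lemma \ref{l:key} is DeBacker's descent and recovery, which goes back to \cite{Ho, MP}; see \cite{Ya} for a categorical use of Moy--Prasad theory. Lemma \ref{l:MW} uses an idea of M{\oe}glin and Waldspurger \cite{MW}, and Theorem \ref{th:lce} is modeled on \cite{HC, AK}.

\section{Sheaves on polar subsets}

We fix notation, describe the sheaf theory we use, and prove that sheaves on a polar subset descend to the twisted Levi subgroup.

\subsection{Reductive groups}

Let $k$ be algebraically closed of characteristic $p>0$, and let $F=k\lr{t}$. Let $G$ be a connected reductive $F$-group that splits over a tame extension. We assume that $p$ does not divide the order of its absolute Weyl group $W$. Twisted Levi subgroups inherit both assumptions.

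A \emph{point} of a scheme or stack means a point with values in an algebraically closed extension of $k$. Our constructions commute with such extensions, and we make them without changing notation.

\sss{Moy--Prasad gradings}\label{sss:MP}
Write $G$ as the form of a reductive $k$-group $G_0$ given by a pinned action of $\mu_m=\mathrm{Gal}(k\lr{t^{1/m}}/F)$. Let $S_0$ be the identity component of the fixed points in the pinned torus. Then $\frA=X_*(S_0)_\RR$ is an apartment in the extended building $\frB(G)$.

A point $x\in\frA$ defines a grading of $\frg$: a vector $t^iv$, with $v\in\frg_0$ of $S_0$-weight $\alpha$, has degree $\alpha(x)+i$. This gives lattices $\frg_{x,>r}\subset\frg_{x,\ge r}$ with quotient $\frg_{x,=r}$. The image of an element of $\frg_{x,\ge r}$ in this quotient is its \emph{leading term}. We write $G_x$ for the parahoric subgroup, $G_{x,\ge r}$ and $G_{x,>r}$ for its filtration subgroups, and $L_x$ for its reductive quotient, so that $\frl_x=\frg_{x,=0}$.

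Setting $t^{1/m}=1$ identifies the spaces $\frg_{x,=r}$ with the eigenspaces in $\frg_0$ of a diagonalizable subgroup scheme $D_x\subset S_0\times\mu_m$, and $L_x=(G_0^{D_x})^\circ$. An element of $\frg_{x,=r}$ is called nilpotent or semisimple if it is so in $\frg_0$.

For a maximal torus $T$, let $\val$ on $\frt(\overline F)=X_*(T)\otimes\overline F$ be the least valuation of the coordinates. The \emph{depth} of $X\in\frg$ is the valuation of a conjugate in $\frt(\overline F)$ of its semisimple part. Let $\frg_{\ge r}$ and $\frg_{>r}$ be the loci in $L\frg$ of depth $\ge r$ and $>r$. Thus $\frg_{\ge0}$ is the compact locus and $\frg_{>0}$ is the topologically nilpotent locus. An element of $\frg_{x,\ge r}$ has depth at least $r$, with equality exactly when its leading term is not nilpotent. The locus $\frg_{>r}$ is the union of the lattices $\frg_{x,>r}$, $x\in\frB(G)$, and these fall into finitely many conjugacy classes \cite{AD}.

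Fix a nondegenerate symmetric form on $\frg_0$ invariant under $G_0\rtimes\mu_m$. Taking residues against $dt/t$ identifies $L\frg$ with its dual, and $\frg_{x,\ge r}^\bot=\frg_{x,>-r}$.

\begin{lemma}\label{l:JM}
Let $x\in\frA$ and let $e\in\frg_{x,=r}$ be nilpotent. After conjugating $e$ by $L_x$, there is $\phi\in X_*(S_0)$ with the following properties, where $V(i)$ denotes the $i$-th weight space of $\phi$ in $V$.
\begin{enumerate}
\item $e\in\frg_0(2)$, and $[\frg_0(i-2),e]=\frg_0(i)$ for $i\ge1$.
\item The centralizer of $e$ in $G_0$ is smooth and lies in the parabolic subgroup with Lie algebra $\frg_0(\ge0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cocharacters of $G_0$ associated with $e$ have these properties. They depend only on the line through $e$, and they form a torsor under the unipotent radical $U$ of the centralizer \cite[\S5]{Ja}. Choose one, $\phi$. The stabilizer $N$ of the line in $G_0\rtimes\mu_m$ is smooth and equals $Z_N(\phi)\ltimes U$. It contains $D_x$. By the conjugacy of splittings for extensions of a diagonalizable group by $U$ \cite[XVII, 5.1.1]{SGA3}, $D_x$ centralizes a $U$-conjugate of $\phi$. This conjugate factors through $L_x$, and $S_0$ is a maximal torus of $L_x$.
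\end{proof}

If $G'\subset G$ is a twisted Levi subgroup, we view $\frB(G')$ inside $\frB(G)$. The orthogonal decomposition $\frg=\frg'\oplus\frn$ is compatible with the filtrations at points of $\frB(G')$. The next lemma is a standard form of Hensel's lemma; compare \cite{Yu} and \cite[Remark 3.5.8]{NY}.

\begin{lemma}\label{l:Hensel}
Let $x\in\frB(G')$ and $\rho<s$. Let $Y\in\frz(\frg)+\frg'_{x,\ge\rho}$ be such that $\ad Y$ induces bijections $\frn_{x,=a}\to\frn_{x,=a+\rho}$ for all $a$. Let $\bK\subset G_{x,\ge s-\rho}$ be the preimage of $\frn_{x,=s-\rho}$, and let $\bK'=G'_{x,>s-\rho}$. Then
\begin{equation*}
[(Y+\frg'_{x,\ge s})/\bK']\to[(Y+\frg_{x,\ge s})/\bK]
\end{equation*}
is an isomorphism of stacks over $\frg'_{x,=s}$.
\end{lemma}

\begin{proof}
We work with values in any $k$-algebra. If $g\in G_{x,\ge b}$, $b>0$, has leading term $\bar g$, and $X\in Y+\frg_{x,\ge s}$, then
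\begin{equation}\label{eq:Ad}
\Ad(g)X\equiv X+[\bar g,Y]\mod\frg_{x,>b+\rho}.
\end{equation}
So $\bK$ preserves the projection to $\frg'_{x,=s}$. If the $\frn$-component of $X$ lies in $\frn_{x,\ge a}$ with $a\ge s$, an element of $\bK\cap G_{x,\ge a-\rho}$ moves it into $\frn_{x,>a}$. These corrections converge, so $X$ is $\bK$-conjugate into $\frg'$.

Now suppose that $g\in\bK$ and that $X$ and $\Ad(g)X$ both lie in $\frg'$. Write $g=g_1g'$ with $g'\in\bK'$ and $g_1\in\bK\cap G_{x,\ge b}$. By \eqref{eq:Ad} the $\frn$-component of $\bar g_1$ is zero, so we can change $g'$ and increase $b$ to the next jump. In the limit, $g\in\bK'$.
\end{proof}

\subsection{Polar subsets}

\sss{Polar data}
Under our identification, a polar datum \cite[Definition 2.6.2]{NY} is a twisted Levi subgroup $M$ with an element $\la\in\frz(\fm)$, taken modulo elements of positive depth, such that $\val\alpha(\la)\le0$ for all absolute roots $\alpha$ outside $M$. We always fix a representative $\la$; its centralizer is $M$. The polar subset is
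\begin{equation*}
Z=Z_{(M,\la)}=\chi^{-1}\chi(\la+\fm_{>0}).
\end{equation*}
We use two results proved in \cite[Lemma 2.6.3, Theorem 2.6.7]{NY}. The stabilizer of $(M,\la)$ in $G$ is $M$. The polar subsets, indexed by conjugacy classes of polar data, partition $L\frg$, and polar data that are conjugate over an extension of $F$ are conjugate over $F$.

A subset of $L\frg$ is \emph{fp-closed} if its intersection with each lattice $\La$ is the preimage of a closed subset of some finite-dimensional quotient $\La/\La'$.

\begin{lemma}\label{l:polar}
\begin{enumerate}
\item Polar subsets are fp-closed. For given $\La$, one lattice $\La'$ works for all of them.
\item The map $f:[\fm_{>0}/LM]\to[Z/LG]$, $A\mapsto\la+A$, induces equivalences on groupoids of points.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a maximal torus $T\subset M$. For $X\in\frg$, let $a\in\frt(\overline F)$ lie over $\chi(X)$, chosen so that $\delta=\val(a-\la)$ is maximal. Then $X\in Z$ if and only if $\delta>0$. Consider
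\begin{equation*}
Q_\la(X)=\prod_{w\in W}(wa-\la)\in\mathrm{Sym}(\frt(\overline F)).
\end{equation*}
By Chevalley's theorem this is a polynomial in $X$ and $\la$. By Gauss's lemma its valuation is $\sum_w\val(wa-\la)$. The choice of $a$ gives $\val(wa-\la)=\min(\delta,\val(w\la-\la))$. Also $\val(w\la-\la)\le0$ for $w\notin W_M$. Hence
\begin{equation*}
X\in Z\iff\val Q_\la(X)>\sum_{w\notin W_M}\val(w\la-\la),
\end{equation*}
which is an fp-closed condition. The right side is at most $0$, and $\la$ is bounded if $Z$ meets $\La$. This gives the uniformity.

(2) Let $X$ have semisimple part $X_s$, and choose a maximal torus whose Lie algebra contains $X_s$. The roots with $\val\alpha(X_s)>0$ define a twisted Levi subgroup $M_X$. It contains the centralizer of $X_s$, so it is independent of the torus. Let $\la_X$ be the component of $X$ in $\frz(\fm_X)$. Then $(M_X,\la_X)$ is a polar datum, and it equals $(M,\la)$ exactly when $X\in\la+\fm_{>0}$. The two quoted results now give essential surjectivity and full faithfulness.
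\end{proof}

\sss{The first step towards $M$}\label{sss:step}
Suppose $M\ne G$. Let $\rho\le0$ be the least of the numbers $\val\alpha(\la)$. The roots with $\val\alpha(\la)>\rho$ define a twisted Levi subgroup $G'$ with $M\subset G'\subsetneq G$, and $(M,\la)$ is a polar datum for $G'$. Let $\mu$ be the component of $\la$ in $\frz(\frg')$. Then $\la-\mu$ has depth $>\rho$, and all eigenvalues of $\ad\mu$ on $\frn$ have valuation $\rho$.

Lemma \ref{l:Hensel} therefore applies to $Y=\mu$ at any $x\in\frB(G')$. It also applies to $Y=\la+A$, if $x\in\frB(M)$ and $A\in\fm_{x,\ge0}\cap\fm_{>0}$. Indeed, the leading term of $Y-\mu$ in degree $\rho$ is then nilpotent and commutes with $\mu$.

\subsection{Sheaves and their coefficients}

\sss{Conventions}\label{sss:conv}
Fix $\ell\ne p$. We use the cocomplete categories $D(-)$ of $\Ql$-sheaves of \cite[\S5]{BKV1}. On a scheme of finite type this is the ind-completion of the bounded constructible category. Restrictions and stalks are taken with $!$-pullback. A \emph{constant} sheaf is a $!$-pullback from a point, and $\Hom$ denotes the derived Hom. We put $D_{LG}(L\frg)=D([L\frg/LG])$. In \cite{NY} this category is normalized by half-densities, which changes the objects below by shifts and twists.

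By noetherian induction, a sheaf on a scheme of finite type vanishes if its stalks at all points vanish. For an ind-fp-proper map $\pi$, the functor $\pi^!$ has a left adjoint $\pi_!$ that satisfies base change \cite[Proposition 5.3.7]{BKV1}. Suppose in addition that $\pi$ maps onto the points of $[Z/LG]$, with $Z$ fp-closed. Then $\pi^!$ is conservative. Indeed, the constructible topology of $Z\cap\La$ is compact, so one fp-proper piece of the source already covers it, and that piece is defined over a finite-dimensional quotient.

\sss{Coefficients}
Let $\cF\in D_{LG}(L\frg)$ and let $\La'\subset\La$ be lattices. Restrict $\cF$ to $\La$ and apply the right adjoint of the fully faithful pullback along $\La\to\La/\La'$. We obtain
\begin{equation*}
\cF_{\La/\La'}\in D(\La/\La').
\end{equation*}
Shrinking $\La$ corresponds to restriction. Enlarging $\La'$ corresponds to $*$-direct image, up to shift and twist. The stalk at $X$ is
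\begin{equation*}
\cF(X+\La'):=\Hom(\omega_{X+\La'},\cF|_{X+\La'}),
\end{equation*}
which should be thought of as the average of a distribution over the coset. We abbreviate $\cF_{x,r}=\cF_{\frg_{x,\ge r}/\frg_{x,>r}}$.

The functors $\cF\mapsto\cF_{\La/\La'}$ preserve colimits and are jointly conservative. They have left adjoints $\Av$, given by $!$-averaging over an Iwahori subgroup followed by an ind-fp-proper direct image. So they also preserve limits, and $\Av(C)$ is compact for constructible $C$.

\begin{defn}\label{d:support}
A sheaf $\cF$ is \emph{supported} on a closed invariant subset $Z\subset L\frg$ if $\cF(X+\La)=0$ for every point $X$ and lattice $\La$ such that $X+\La$ has no point in $Z$.
\end{defn}

If $Z$ is fp-closed, this says that $\cF_{\La/\La'}$ vanishes on the open complement of the image of $Z\cap\La$, for all $\La$ and all small $\La'$. These sheaves form the full subcategory $D([Z/LG])$, which is closed under limits and colimits. If $Z$ is a decreasing intersection of fp-closed subsets $Z_n$, then by quasi-compactness $\cF$ is supported on $Z$ exactly when it is supported on every $Z_n$.

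\sss{Fourier transform}
The definition of character sheaves rests on the equivariant Fourier transform of \cite[\S3.2]{NY}; see also \cite{Be}. It is an autoequivalence $\cF\mapsto\wh\cF$ of $D_{LG}(L\frg)$ such that, up to the normalizing shift and twist,
\begin{equation}\label{eq:FT}
\wh\cF_{\La'^\bot/\La^\bot}\cong\FT(\cF_{\La/\La'}),
\end{equation}
compatibly with change of lattices. Here $\FT$ is the Fourier--Deligne transform. We take this functor from \cite{NY} and use no other property of it.

\subsection{Descent to the twisted Levi subgroup}

Fix a polar datum $(M,\la)$. For $\cF\in D_{LG}(L\frg)$, let $\cF^M$ be its pullback to $\fm_{>0}$ along $A\mapsto\la+A$. We view it as an object of $D_{LM}(L\fm)$ supported on $\fm_{>0}$. For a point $Y$, let $\cF[Y,x,s]\in D(\frg_{x,=s})$ be the restriction of $\cF_{\La/\frg_{x,>s}}$ to $Y+\frg_{x,=s}$, for any large $\La$.

\begin{lemma}\label{l:coeff}
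Let $x\in\frB(M)$, $A\in\fm_{x,\ge0}\cap\fm_{>0}$ and $s>0$.
\begin{enumerate}
\item Up to shift and twist, $\cF^M[A,x,s]$ is the direct image of $\cF[\la+A,x,s]$ along $\frg_{x,=s}\to\fm_{x,=s}$.
\item Restriction gives $\cF(\la+A+\frg_{x,>0})\cong\cF^M(A+\fm_{x,>0})$. If $\cF^M$ is constant on the second coset, then $\cF$ is constant on the first.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:Hensel} to $Y=\la+A$ and the subgroup $G'$ of \S\ref{sss:step}. The groups $\bK$ and $\bK'$ are connected and pro-unipotent, so forgetting equivariance under them is fully faithful. This gives the analog of (1) for the restriction from $\frg$ to $\frg'$. Taking $s$ small gives the analog of (2). Repeat with $G'$ in place of $G$ until $M$ is reached.
\end{proof}

\begin{theorem}\label{th:descent}
The functor $\cF\mapsto\cF^M$ is an equivalence from $D([Z/LG])$ to $D([\fm_{>0}/LM])$.
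\end{theorem}

\begin{proof}
We may assume $M\ne G$. Let $Z'\subset L\frg'$ be the polar subset of $(M,\la)$ for $G'$. By induction on $\dim G$, it suffices to treat pullback along $f':[Z'/LG']\to[Z/LG]$. By Lemma \ref{l:polar} for $G$ and $G'$, this map is an equivalence on points.

We have $Z'\subset\mu+\frg'_{>\rho}$. Choose finitely many $x\in\frB(G')$ such that the conjugates of the lattices $\frg'_{x,>\rho}$ cover $\frg'_{>\rho}$, and put
\begin{equation*}
\cX=\coprod_x[(Z'\cap(\mu+\frg'_{x,>\rho}))/G'_x].
\end{equation*}
The map $a:\cX\to[Z'/LG']$ is ind-fp-proper and surjective on points.

The same holds for $b=f'\circ a$. To see this, use Lemma \ref{l:Hensel} with $s$ slightly larger than $\rho$ to write
\begin{equation*}
[(\mu+\frg'_{x,>\rho})/G'_x]\cong[(\mu+\frg_{x,>\rho})/G'_xG_{x,>0}].
\end{equation*}
Let $\bar\mu\in\frg_{x,=\rho}$ be the leading term of the component of $\mu$ in $[\frg,\frg]$. It is semisimple, so its $L_x$-orbit is closed. The identity component of its stabilizer is the reductive quotient of $G'_x$. The stack above is therefore finite and finitely presented over $[L\frg/G_x]$, which is ind-fp-proper over $[L\frg/LG]$.

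By \S\ref{sss:conv} and the Barr--Beck theorem, $a^!$ and $b^!=a^!f'^!$ are monadic. It remains to show that $a^!a_!\to b^!b_!$ is an isomorphism. By base change this map is induced by
\begin{equation*}
\cX\times_{[Z'/LG']}\cX\to\cX\times_{[Z/LG]}\cX,
\end{equation*}
a map of ind-fp-proper spaces over $\cX$ that is bijective on points. Work over an affine chart of $\cX$. Each fp-proper piece of the source maps by a universal homeomorphism onto a finitely presented closed subspace of the target. These images are cofinal, by compactness of the constructible topology. Universal homeomorphisms do not change $\ell$-adic sheaves, so the two monads agree.
\end{proof}

\section{Classification of character sheaves}

We first compute the blocks defined in \cite{NY}. We then show that they account for all sheaves satisfying the natural support conditions.

\subsection{Parahoric induction}

\sss{Recollections on the generalized Springer correspondence}\label{sss:Spr}
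Let $H$ be a connected reductive $k$-group for which $p$ is very good. Write $\ind$ for parabolic induction on Lie algebras and $\res$ for its right adjoint. We use the following facts \cite{L-IC, Le, RR1, RR2}.
\begin{enumerate}
\item Equivariant perverse sheaves on the nilpotent cone are semisimple. Each simple one is a summand of $\ind\cL$, for a Levi subgroup $L$ and a simple cuspidal sheaf $\cL$ on the nilpotent cone of $\frl$. The sheaves induced from non-conjugate pairs $(L,\cL)$ are orthogonal in the equivariant derived category.
\item The sheaf $\cL$ is the clean extension of a local system on one orbit, and its proper parabolic restrictions vanish. The connected stabilizer of a point of the orbit is the product of $Z(L)^\circ$ and a unipotent group. Hence $H^*\End(\cL)$ is the polynomial ring $S=H^*(BZ(L)^\circ)$.
\item The group $W_H(L)=N_H(L)/L$ fixes the class of $\cL$. It is a reflection group acting simply transitively on the parabolic subgroups with Levi factor $L$. There is a canonical isomorphism $H^*\End(\ind\cL)\cong\Ql[W_H(L)]\ltimes S$, compatible with induction in stages.
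\end{enumerate}

\sss{The functors $\Ind_x$ and $\Res_x$}
Until the end of \S\ref{ss:blocks}, $\frA$, $L_x$ and the Iwahori--Weyl group $\wt W$ refer to $M$. For $x\in\frA$ consider
\begin{equation*}
[\frl_x/L_x]\xleftarrow{\ \epsilon_x\ }[\fm_{x,\ge0}/M_x]\xrightarrow{\ \pi_x\ }[L\fm/LM],
\end{equation*}
and put $\Ind_x=\pi_{x!}\epsilon_x^!$. These functors are transitive with respect to parabolic induction. The right adjoint $\Res_x$ sends $\cE$ to $\cE_{x,0}$ with its $L_x$-equivariant structure. It preserves colimits, so $\Ind_x$ preserves compact objects.

\begin{lemma}\label{l:Mackey}
Let $x,y\in\frA$ and $C\in D([\frl_y/L_y])$. Then $\Res_x\Ind_yC$ has an exhaustive filtration indexed by the closed finite unions of $M_x$-orbits on $LM/M_y$. The orbit of $w\in\wt W$ contributes
\begin{equation*}
\ind_P^{L_x}\res_{P'}^{L_{wy}}({}^wC),
\end{equation*}
where $P$ and $P'$ are the images of $M_x\cap M_{wy}$ in $L_x$ and $L_{wy}$.
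\end{lemma}

\begin{proof}
Apply base change to $\pi_x^!\pi_{y!}$ and filter by supports. The stratum of the fiber product indexed by $w$ is the quotient of the Lie algebra of $M_x\cap M_{wy}$ by that group. Let $H$ be the quotient of $M_x\cap M_{wy}$ by a deep congruence subgroup of $M_x$.

A smooth surjection $H_1\to H_2$ of algebraic groups with connected unipotent kernel induces a smooth map $u:[\frh_1/H_1]\to[\frh_2/H_2]$ of relative dimension zero. It satisfies $u^!=u^*$ and $u_*u^!=\mathrm{id}$. Hence the contribution of $w$ is $!$-pullback followed by $*$-direct image along
\begin{equation*}
[\frl_{wy}/L_{wy}]\leftarrow[\frh/H]\to[\frl_x/L_x],
\end{equation*}
with no shift. The parabolic subgroups $P$ and $P'$ have a common Levi quotient $L''$, and $H\to P\times_{L''}P'$ is a surjection of the kind just considered. So we may replace $[\frh/H]$ by $[\frp/P]\times_{[\frl''/L'']}[\frp'/P']$. Base change gives the formula.
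\end{proof}

\subsection{The structure of the blocks}\label{ss:blocks}

\sss{Polar-cuspidal data}
Let $\frA_x$ be the affine span of the facet of $x$. The group $L_x$ depends only on $\frA_x$. Up to conjugacy, a polar-cuspidal datum $\xi$ refining $(M,\la)$ is a pair $(\frA_x,\cL)$, where $\cL$ is a simple cuspidal sheaf on the nilpotent cone of $\frl_x$. The $\wt W$-orbits of such pairs form a finite set $\Xi(M,\la)$.

Let $\cK_\xi\in D([Z/LG])$ correspond to $\Ind_x\cL$ under Theorem \ref{th:descent}, and let $\cS_\xi=\wh\cK_\xi$. Up to shift, these are the complexes of \cite[\S3.3]{NY}. Let $\OS_\xi$ and $\CS_\xi$ be the cocomplete stable subcategories they generate. Let $\OS_{(M,\la)}$ and $\CS_{(M,\la)}$ be generated by these for all $\xi\in\Xi(M,\la)$.

By \S\ref{sss:Spr}(1) and transitivity of induction, for $\cE\in D([Z/LG])$ we have
\begin{equation}\label{eq:orth}
\cE\text{ is right orthogonal to }\OS_{(M,\la)}\iff(\cE^M)_{x,0}=0\text{ for all }x\in\frA.
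\end{equation}

\sss{The algebra $\HH_\xi$}
Put $S_\xi=H^*(BZ(L_x)^\circ)$ and
\begin{equation*}
\Ga_\xi=\Stab_{\wt W}(\frA_x,\cL)/W(L_x).
\end{equation*}
The affine root hyperplanes cut $\frA_x$ into chambers. If $z$ is a generic point of a wall, \S\ref{sss:Spr}(3) for $L_z$ gives an element of $\Ga_\xi$ that acts as the reflection in this wall. These reflections generate a Coxeter group $\Ga^a_\xi$ acting simply transitively on the chambers. In particular, $\cK_\xi$ does not depend on the chamber containing $x$. We have $\Ga_\xi=\Ga^a_\xi\rtimes\Omega_\xi$, where $\Omega_\xi$ is the stabilizer of that chamber.

For $\omega\in\Omega_\xi$, choose a representative in $M(F)$ and an isomorphism ${}^\omega\cL\cong\cL$. These choices give an automorphism $T_\omega$ of $\cK_\xi$. The $T_\omega$ multiply according to a $2$-cocycle $\natural$ on $\Omega_\xi$, which we inflate to $\Ga_\xi$. Define the graded algebra
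\begin{equation*}
\HH_\xi=\Ql[\Ga_\xi,\natural]\ltimes S_\xi,
\end{equation*}
with the generators of $S_\xi$ in degree $2$ and zero differential. It is the degenerate double affine Hecke algebra of $\Ga_\xi$ with all parameters zero, twisted by $\natural$. A dg module is \emph{torsion} if $S_\xi^{>0}$ acts locally nilpotently on its cohomology.

The center of $M(F)$ gives a subgroup of finite index in $\Omega_\xi$ whose elements $T_\omega$ are central. So $\Ql[\Ga_\xi,\natural]$ is finite over a finitely generated central subalgebra, and its simple modules are finite-dimensional.

\begin{theorem}\label{th:blocks}
\begin{enumerate}
\item The categories $\CS_\xi$ attached to non-conjugate polar-cuspidal data are mutually orthogonal.
\item The dg algebra $\End(\cS_\xi)$ is quasi-isomorphic to $\HH_\xi$.
\item The functor $V\mapsto V\otimes_{\HH_\xi}\cS_\xi$ is an equivalence from torsion right dg $\HH_\xi$-modules to $\CS_\xi$.
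\end{enumerate}
\end{theorem}

\begin{proof}
We prove the same statements for $\cK_\xi$. Distinct polar subsets are disjoint and fp-closed, so sheaves on them are orthogonal. By Theorem \ref{th:descent} we may work on $L\fm$, with $\cK=\Ind_x\cL$. We drop the index $\xi$.

\emph{Morphisms.} Let $\cL'$ be cuspidal on $\frl_y$. In Lemma \ref{l:Mackey}, the contribution of $w$ to $\Res_x\Ind_y\cL'$ vanishes unless $P'=L_{wy}$, and then it is perverse. So $\Res_x\Ind_y\cL'$ is a direct sum of simple perverse sheaves. Since they are uniformly bounded below, $\Hom(\cL,-)$ commutes with this sum. The sheaf $\cL$ occurs in the contribution of $w$ exactly when $w$ carries $(\frA_y,\cL')$ to $(\frA_x,\cL)$, and then it occurs once.

It follows that $\Hom(\cK,\Ind_y\cL')=0$ for non-conjugate data. It also follows that $H^*\End(\cK)=A^0\otimes S$, where $A^0$ is in degree zero and has a filtration with one-dimensional pieces indexed by $\Ga$.

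\emph{Relations.} Let $z$ lie in the closure of the chamber of $x$. Then $\cK=\Ind_z(\ind\cL)$, so $\Ql[W_{L_z}(L_x)]\ltimes S$ maps to $H^*\End(\cK)$. This gives an element $T_s$ for each simple reflection $s$ of $\Ga^a$. Each Coxeter relation, and each relation with $S$, holds in one such algebra. The $T_s$ are canonical, so $T_\omega T_sT_\omega^{-1}=T_{\omega s\omega^{-1}}$. We obtain a homomorphism $\HH\to H^*\End(\cK)$.

Say that an element of $A^0$ has \emph{index} $w\in\Ga$ if it lies in the step of the filtration given by the closure of the orbit of $w$, and has nonzero image in the piece of $w$. The indices of the $T_\omega$ run through $\Omega$.

Suppose that $T$ has index $w$ and that $sw$ is longer than $w$. Take $z$ generic on the face of $s$, and filter $A^0=H^0\Hom(\ind\cL,\Res_z\cK)$ by $M_z$-orbits. This filtration is coarser than the previous one, and it is stable under composition on the right with $T_s$. The points $x$ and $wx$ lie on the same side of the wall. So the piece of the $M_z$-orbit of $w$ is $H^0\End(\ind\cL)=\Ql\oplus\Ql T_s$. Its subspace coming from the $M_x$-orbit of $w$ is spanned by the identity, and the quotient is the piece of $sw$. Hence $T\circ T_s$ has index $sw$. By induction every index is attained, and $\HH\cong H^*\End(\cK)$.

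\emph{Formality.} The group $M$, the finite cover of the nilpotent orbit that defines $\cL$, and representatives of generators of $\Omega$ can all be defined using a finite field $\FF_q\subset k$. The automorphism $c\mapsto c^q$ of $k$ then induces an automorphism $\sigma$ of the dg algebra $\End(\cK)$. After enlarging $\FF_q$, it fixes all $T_s$ and $T_\omega$. Replacing $\sigma$ by its inverse if necessary, it acts on $\HH^{2i}$ by $q^i$.

Pass to a minimal $A_\infty$-model $(\HH,m_n)$, on which $\sigma$ has components $\sigma_n$ of degree $1-n$. Conjugation by $\sigma_1$ multiplies an operation of degree $j$ by $q^{j/2}$. So successive changes of coordinates make $\sigma_n=0$ for all $n\ge2$. Then $m_n$ commutes with $\sigma_1$. Since it has degree $2-n$, it vanishes for $n\ne2$. This proves (2).

\emph{A compact generator.} Form the Koszul complexes $\cL^+=\Ql\otimes_S\cL$ and
\begin{equation*}
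\cK^+=\Ind_x\cL^+=(\Ql\otimes_S\HH)\otimes_\HH\cK.
\end{equation*}
By \S\ref{sss:Spr}(2), $\cL^+$ is a shift of a summand of the $!$-average of a skyscraper sheaf at a point of the cuspidal orbit. Thus $\Hom(\cL^+,-)$ is a summand of a stalk functor, up to shift, and $\cK^+$ is compact in $D_{LM}(L\fm)$. Each generator of $S$ acts by zero on the non-equivariant sheaf underlying $\cL$, so inverting it kills $\cL$. Hence $\cL$ lies in the cocomplete subcategory generated by $\cL^+$, and $\cK^+$ generates $\OS_\xi$.

The compact generators of different blocks are orthogonal, which gives (1). The module $\Ql\otimes_S\HH$ is a compact generator of the torsion modules. The functor $-\otimes_\HH\cK$ is fully faithful on it and sends it to $\cK^+$. This gives (3).
\end{proof}

\sss{Simple character sheaves}\label{sss:simple}
For a simple right $\Ql[\Ga_\xi,\natural]$-module $V$, put
\begin{equation*}
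\cK_{\xi,V}=V\otimes_{\Ql[\Ga_\xi,\natural]}\cK_\xi,\qquad\cS_{\xi,V}=\wh\cK_{\xi,V},
\end{equation*}
with the derived tensor product. The dg algebra $\End(\cK_\xi^+)$ has cohomology in degrees $\le0$, with $H^0=\Ql[\Ga_\xi,\natural]$. This gives a $t$-structure on the block. The complex $\Hom(\cK_\xi^+,\cK_\xi)=\Hom_{S_\xi}(\Ql,\HH_\xi)$ is a shift of a free $\Ql[\Ga_\xi,\natural]$-module of rank one. So $\Hom(\cK_\xi^+,\cK_{\xi,V})$ is $V$, up to that shift and a sign character.

Up to a common shift, the $\cS_{\xi,V}$ are therefore the simple objects in the heart of $\CS_\xi$. We call them the \emph{simple character sheaves}.

\subsection{Characterization by supports}

\begin{lemma}\label{l:compact}
Every $\cS_\xi$ is supported on $\frg_{\ge0}$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the cocomplete subcategory generated by the compact objects $\Av(C)$, with $C$ constructible on some $\La/\frg_{x,>0}$. By \eqref{eq:FT} and adjunction, the Fourier transform of $\Av(C)$ is the average of a sheaf on $\frg_{x,\ge0}/\La^\bot$. It is therefore supported on $\frg_{\ge0}$.

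Suppose $\cF$ is right orthogonal to $\mathcal C$. Then $\cF(Y+\frg_{x,>0})=0$ for all $x$ and $Y$. By Lemma \ref{l:coeff}(2), all $(\cF^M)_{x,0}$ vanish, so $\Hom(\cK_\xi,\cF)=0$. Hence $\cK_\xi\in\mathcal C$.
\end{proof}

Call $\cF\in D_{LG}(L\frg)$ \emph{degenerate} if, for all $x$ and all $s>0$, the sheaf $\cF_{\frg_{x,\ge-s}/\frg_{x,>0}}$ is supported on the elements whose leading term in $\frg_{x,=-s}$ is nilpotent. A sheaf supported on $\frg_{\ge0}$ is degenerate, by \S\ref{sss:MP}.

\begin{lemma}\label{l:key}
If $\cF$ is degenerate and $\cF_{x,0}=0$ for all $x$, then $\cF_{\frg_{x,\ge-s}/\frg_{x,>0}}=0$ for all $x$ and all $s\ge0$.
\end{lemma}

\begin{proof}
Let $\Sigma\subset\frA\times\RR_{\ge0}$ be the set of pairs $(x,s)$ for which this sheaf is nonzero. If $(y,s')$ is close to $(x,s)$, then $\frg_{y,\ge-s'}\subset\frg_{x,\ge-s}$ and $\frg_{y,>0}\supset\frg_{x,>0}$. So $\Sigma$ is closed. It is also stable under a cocompact lattice of translations of $\frA$. If it is nonempty, it contains a pair $(x,s)$ with $s$ minimal, and $s>0$ by assumption.

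Choose a point $X\in\frg_{x,\ge-s}$ with $\cF(X+\frg_{x,>0})\ne0$. Its leading term $e$ is nilpotent, possibly zero. Conjugate $X$ by $G_x$ and take $\phi$ as in Lemma \ref{l:JM}. For small $\varepsilon>0$, put $y=x+\varepsilon\phi$. Then $X\in\frg_{y,\ge-s+\varepsilon}$, and
\begin{equation*}
\frg_{y,>0}/\frg_{x,>0}=\frl_x(\ge1)\subset[\frg_{x,=s},e].
\end{equation*}
Modulo $\frg_{x,>0}$, the group $G_{x,\ge s}$ moves $X$ by the translations $[\bar g,e]$, $\bar g\in\frg_{x,=s}$, with connected stabilizer. By equivariance, $\cF_{\frg_{x,\ge-s}/\frg_{x,>0}}$ is constant on $X+\frl_x(\ge1)$. Therefore
\begin{equation*}
\cF(X+\frg_{y,>0})\cong\cF(X+\frg_{x,>0})\ne0.
\end{equation*}
So $(y,s-\varepsilon)\in\Sigma$, contradicting the minimality of $s$.
\end{proof}

\begin{prop}\label{p:main}
Let $\cF\in D_{LG}(L\frg)$ be such that $\wh\cF$ is supported on $\frg_{\ge0}$. Then for every polar datum $(M,\la)$, the sheaf $\cF^M$ lies in the category $\OS_{(M,0)}$ of the group $M$.
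\end{prop}

\begin{proof}
We first show that $\wh{\cF^M}$ is degenerate. Let $x\in\frB(M)$ and $s>0$. For any point $Y$, the Fourier transform of $\cF[Y,x,s]$ is obtained from $\wh\cF_{\frg_{x,\ge-s}/\La^\bot}$ by tensoring with an Artin--Schreier sheaf and taking the direct image to $\frg_{x,=-s}$. So it is supported on nilpotent elements.

Let $A\in\fm_{x,\ge0}$. If $A\notin\fm_{>0}$, then $\cF^M[A,x,s]=0$. If $A\in\fm_{>0}$, then by Lemma \ref{l:coeff}(1) the Fourier transform of $\cF^M[A,x,s]$ is, up to shift and twist, the restriction to $\fm_{x,=-s}$ of that of $\cF[\la+A,x,s]$. In both cases it is supported on nilpotent elements.

Split $\fm_{x,\ge0}/\fm_{x,>s}=V\oplus\fm_{x,=s}$. We have checked on stalks that the partial Fourier transform of $(\cF^M)_{\fm_{x,\ge0}/\fm_{x,>s}}$ in the second factor is supported over the nilpotent elements of $\fm_{x,=-s}$. This stays true after the Fourier transform in $V$. So $\wh{\cF^M}$ is degenerate.

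Let $R$ be the right adjoint of the inclusion of $\OS_{(M,0)}$, and let $\cE$ be the cone of $R\cF^M\to\cF^M$. By Lemma \ref{l:compact} for $M$, the sheaf $\wh\cE$ is degenerate. By \eqref{eq:orth} all $\cE_{x,0}$ vanish, hence so do all $\wh\cE_{x,0}$. Lemma \ref{l:key} and \eqref{eq:FT} give $\cE_{\fm_{x,\ge0}/\fm_{x,>s}}=0$ for all $x$ and $s$. Thus $\cE$ restricts to zero on each $\fm_{x,\ge0}$. For $x$ in an alcove, $[\fm_{x,>0}/M_x]\to[\fm_{>0}/LM]$ is ind-fp-proper and surjective on points. Hence $\cE=0$.
\end{proof}

\begin{theorem}\label{th:support}
Let $\cF\in D_{LG}(L\frg)$.
\begin{enumerate}
\item $\cF$ lies in $\CS_{(M,\la)}$ if and only if it is supported on $\frg_{\ge0}$ and is the Fourier transform of a sheaf supported on $Z_{(M,\la)}$.
\item If $\cF$ is nonzero and supported on $\frg_{\ge0}$, then after an extension of $k$ there is a polar-cuspidal datum $\xi$ with $\Hom(\cS_\xi,\cF)\ne0$.
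\end{enumerate}
\end{theorem}

\begin{proof}
Write $\cF=\wh\cE$. In (1), necessity is Lemma \ref{l:compact}. Sufficiency follows from Proposition \ref{p:main} for $\cE$, together with Theorem \ref{th:descent}.

For (2), choose $\La'\subset\La$ with $\cE_{\La/\La'}\ne0$ and with $\La'$ as in Lemma \ref{l:polar}(1). Choose a point $X$ with $\cE(X+\La')\ne0$. This coset lies in a single polar subset $Z_{(M,\la)}$, so $\cE$ has nonzero restriction to that subset. By Proposition \ref{p:main} and Theorem \ref{th:descent}, the restriction lies in $\OS_{(M,\la)}$. Hence $\Hom(\cK_\xi,\cE)\ne0$ for some $\xi$.
\end{proof}

\subsection{Orbital sheaves}

Let $\Orb_\la\subset D_{LG}(L\frg)$ be the category of sheaves supported on the fiber of $\chi$ through $\la$, in the sense of Definition \ref{d:support}. This fiber is the intersection of the fp-closed subsets
\begin{equation*}
Z_n=t^nZ_{(M,t^{-n}\la)}=\chi^{-1}\chi(\la+\fm_{>n}),\qquad n\ge0.
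\end{equation*}
So $\Orb_\la$ is closed under limits and colimits. Theorem \ref{th:descent}, applied to each $Z_n$, identifies it with the category $\Orb_0$ of the group $M$. Let $i_c:\frg_{\ge0}\hookrightarrow L\frg$ be the inclusion.

\begin{theorem}\label{th:orbital}
The functor $\cE\mapsto i_{c*}i_c^!\wh\cE$ is an equivalence from $\Orb_\la$ to $\CS_{(M,\la)}$.
\end{theorem}

We need two lemmas about the nilpotent fiber.

\begin{lemma}\label{l:MW}
If $\cE\in\Orb_0$ is nonzero, then $\cE_{x,0}\ne0$ for some $x$.
\end{lemma}

\begin{proof}
For a large integer $n$, some coset of $\frg_{x,>n}$ has a nonzero coefficient. The pullback of $\cE$ under multiplication by $t^n$ is degenerate. By Lemma \ref{l:key}, $\cE_{x,n}\ne0$ for some $x$.

Consider all triples $(x,r,e)$ with $x\in\frA$, $r\in\RR$, and $e$ a point at which $\cE_{x,r}$ has nonzero stalk. Each such $e$ is nilpotent. Choose a triple for which the dimension $d$ of the $G_0$-orbit of $e$ is maximal, and take $\phi$ as in Lemma \ref{l:JM}. Let $\wt e\in\frg$ be the lift of $e$ that is homogeneous for $x$. For every $\tau\in\RR$ it is homogeneous of degree $r+2\tau$ for $x+\tau\phi$. Put
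\begin{equation*}
c(\tau)=\cE(\wt e+\frg_{x+\tau\phi,>r+2\tau}).
\end{equation*}
We claim that the isomorphism class of $c(\tau)$ is locally constant in $\tau$. Then $c(-r/2)\cong c(0)\ne0$, which proves the lemma.

The argument is the same near every $\tau$, so we give it near $0$. For small $\tau>0$, the coset is the preimage of the affine space $A^+=e+\frg_{x,=r}(>2)$. For small $\tau<0$, it is the preimage of $A^-=e+\frg_{x,=r}(<2)$. Let $U^\pm\subset L_x$ be the unipotent subgroups on which $\phi$ has positive and negative weights.

The orbit $U^+e\subset A^+$ is open by Lemma \ref{l:JM}(1), and closed because $U^+$ is unipotent. The stabilizer is normalized by $\phi$, hence connected. So $\cE_{x,r}$ is constant on $A^+$, and $c(\tau)\cong c(0)$ for small $\tau>0$.

By maximality, $\cE_{x,r}$ is supported on the closed set $C$ of nilpotent elements whose $G_0$-orbit has dimension at most $d$. The action $z\mapsto z^2\Ad\phi(z^{-1})$ of $\Gm$ contracts $A^-$ to $e$, and it preserves $C$ and $U^-e$. Near $e$, the set $C$ lies in $G_0e$. So the tangent space of $C\cap A^-$ at $e$ is contained in
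\begin{equation*}
[\frg_0,e]\cap\frg_{x,=r}(<2)=[\frl_x(<0),e].
\end{equation*}
This is the tangent space of the orbit $U^-e\subset C\cap A^-$, which is closed and isomorphic to $U^-$ by Lemma \ref{l:JM}(2). Thus $U^-e$ contains a neighborhood of $e$ in $C\cap A^-$. By contraction, $C\cap A^-=U^-e$. The sheaf is constant on this affine space, so for small $\tau<0$ we get $c(\tau)\cong c(0)$ up to shift and twist. The claim, understood up to shift and twist, follows.
\end{proof}

Let $P$ be the left adjoint of the inclusion of $\Orb_0$ in $D_{LG}(L\frg)$.

\begin{lemma}\label{l:Braden}
For $\xi\in\Xi(G,0)$ and all $x$, the map $(\cK_\xi)_{x,0}\to(P\cK_\xi)_{x,0}$ is an isomorphism.
\end{lemma}

\begin{proof}
We have $P=\colim P_n$, where $P_n$ is left adjoint to the inclusion of the sheaves supported on $\frg_{>n}$. It suffices to treat $P_n$.

Write $\cK_\xi=\Ind_y\cL$. Let $V=\frg_{y,\ge0}/\frg_{y,\ge N}$, with $N$ so large that $\frg_{>n}\cap\frg_{y,\ge0}$ is the preimage of a closed subset of $V$. Let $j$ be the inclusion of the open complement. Let $B$ be the result of applying $j_!j^*$ to the pullback of $\cL$ to $V$. We also write $B$ for its pullback to $\frg_{y,\ge0}$. The fiber of $\cK_\xi\to P_n\cK_\xi$ is $\pi_{y!}B$.

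By base change along $LG/G_y$, it suffices to show that $B_{x,0}=0$ for every $x\in\frB(G)$, where $B$ is now viewed as a non-equivariant sheaf on $L\frg$. Since $B$ is $G_y$-equivariant, we may take $x$ rational and in $\frA$. We may also assume $\frg_{y,\ge N}\subset\frg_{x,>0}$.

A suitable multiple of the grading at $x$ defines an action of $\Gm$ on $V$. It combines loop rotation with a cocharacter of $S_0$, so it preserves depth. On $\frl_y$ it acts through a cocharacter of $S_0$. Hence $B$ is $\Gm$-equivariant. Up to shift and twist, $B_{x,0}$ is the $*$-direct image to $V^0$ of the $!$-restriction of $B$ to $V^{\ge0}$. By Braden's theorem \cite{Br}, this is the $!$-direct image to $V^0$ of the $*$-restriction of $B$ to $V^{\le0}$.

That $*$-restriction is zero. Indeed, a point of $V^{\le0}$ is represented by a finite sum $X$ of homogeneous elements of degree $\le0$. Then $\chi(X)$ involves no positive powers of $t$. If the point lies over the support of $\cL$, then $X$ is topologically nilpotent. So $\chi(X)=0$ and $X\in\frg_{>n}$.
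\end{proof}

\begin{proof}[Proof of Theorem \ref{th:orbital}]
Let $R:D([Z/LG])\to\OS_{(M,\la)}$ be the right adjoint of the inclusion. It preserves colimits, since the $\cK_\xi^+$ are compact.

We first show that $\wh{R\cE}\cong i_{c*}i_c^!\wh\cE$. Let $\cE'$ be the cone of $R\cE\to\cE$. Over any extension of $k$, we have $\Hom(\cK_\xi,\cE')=0$ for every polar-cuspidal datum $\xi$. For $\xi$ refining $(M,\la)$ this follows from \eqref{eq:orth}, and for the others the supports are disjoint. By Lemma \ref{l:compact} and Theorem \ref{th:support}(2), $i_c^!\wh{\cE'}=0$. Since $\wh{R\cE}$ is supported on $\frg_{\ge0}$, the assertion follows.

It remains to show that $R:\Orb_\la\to\OS_{(M,\la)}$ is an equivalence. By descent we may assume $(M,\la)=(G,0)$. Then $P$ is left adjoint to $R$. By Lemma \ref{l:Braden} and \eqref{eq:orth}, the unit $\mathrm{id}\to RP$ is an isomorphism on the generators $\cK_\xi$, hence everywhere. By Lemma \ref{l:MW} and \eqref{eq:orth}, $R$ is conservative. A conservative functor with a fully faithful left adjoint is an equivalence.
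\end{proof}

\begin{remark}
The theorem extends each $\cS\in\CS_{(M,\la)}$ to a sheaf $\wt\cS$ on all of $L\frg$. The extension depends only on the representative $\la$. The theorem also shows that multiplication by $t$ induces an autoequivalence of $\CS_{(G,0)}$, because it preserves the nilpotent fiber.
\end{remark}

\section{Properties of character sheaves}

We deduce finiteness, local expansions and constructibility, and then compare with harmonic analysis.

\subsection{Admissibility}

\begin{defn}
A sheaf $\cF\in D_{LG}(L\frg)$ is \emph{admissible} if every $\cF_{\La/\La'}$ is a bounded constructible complex.
\end{defn}

By \eqref{eq:FT}, the Fourier transform preserves admissibility. Below, a complex of vector spaces is called finite-dimensional if its total cohomology is.

\begin{lemma}\label{l:fin}
Let $B\in D(\mathbb A^n)$. Suppose that over every algebraically closed extension of $k$, the complex $\Hom(C,B)$ is finite-dimensional for every constructible $C$. Then $B$ is constructible.
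\end{lemma}

\begin{proof}
We induct on the largest dimension $d$ of an irreducible $k$-subvariety at whose generic point $B$ has nonzero stalk. Let $H$ be a generic affine subspace of codimension $d$, defined over a transcendental extension. It misses all $k$-subvarieties of dimension less than $d$. It meets each irreducible one of dimension $d$ in a nonempty finite set of generic points.

So $B|_H$ has nonzero stalks only at closed points, and it is the direct sum of the corresponding skyscraper sheaves. Take for $C$ the constant sheaf on $H$. We find that only finitely many subvarieties of dimension $d$ have a nonzero generic stalk, and that these stalks are finite-dimensional. An ind-constructible complex at a generic point is constructible if its stalk is finite-dimensional. Spreading out, we get a constructible $B_1$ supported on these subvarieties and a map $B_1\to B$ that is an isomorphism at their generic points. The cone satisfies the hypothesis with smaller $d$, or is zero.
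\end{proof}

\begin{theorem}\label{th:adm}
Let $\cE$ lie in $\OS_{(M,\la)}$ or in $\Orb_\la$.
\begin{enumerate}
\item $\cE$ is admissible if and only if $\Hom(\cK_\xi^+,\cE)$ is finite-dimensional for all $\xi\in\Xi(M,\la)$.
\item The sheaves $\cS_{\xi,V}$ and $\wt\cS_{\xi,V}$ are admissible. The admissible objects of $\CS_\xi$ are the finite successive extensions of shifts of the $\cS_{\xi,V}$.
\item Every coefficient $\cS_\xi(X+\La)$ is a perfect $\Ql[\Ga_\xi,\natural]$-module. The sheaf $\cS_\xi$ is admissible if and only if $\Ga_\xi$ is finite, that is, if and only if the group $L_x$ in $\xi$ is semisimple.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal C$ be either of the two categories. It is closed under limits and colimits in $D_{LG}(L\frg)$; for $\OS_{(M,\la)}$ this follows from Theorem \ref{th:support}(1). So its inclusion has a left adjoint $P_{\mathcal C}$ that preserves compact objects. The objects $P_{\mathcal C}\cK_\xi^+$ generate $\mathcal C$; for $\Orb_\la$ this follows from Theorem \ref{th:orbital}.

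For constructible $C$ on $\La/\La'$ we have
\begin{equation}\label{eq:Howe}
\Hom(C,\cE_{\La/\La'})=\Hom(P_{\mathcal C}\Av(C),\cE).
\end{equation}
The compact object $P_{\mathcal C}\Av(C)$ is built from the $P_{\mathcal C}\cK_\xi^+$ by finitely many shifts, cones and summands. So \eqref{eq:Howe} is finite-dimensional if all $\Hom(\cK_\xi^+,\cE)$ are. The latter are summands of stalks, so they do not change when $k$ is extended. Lemma \ref{l:fin} then shows that $\cE$ is admissible. Conversely, by Lemma \ref{l:coeff}(2), each $\Hom(\cK_\xi^+,\cE)$ is a shift of a summand of a coefficient of $\cE$. This proves (1).

Part (2) follows from (1) and \S\ref{sss:simple}. For (3), recall that $\Hom(\cK_\xi^+,\cK_\xi)$ is a shift of $\Ql[\Ga_\xi,\natural]$. Apply (1), and apply \eqref{eq:Howe} to $\cE=\cK_\xi$ with $C$ an Artin--Schreier sheaf. Finally, $\Ga_\xi$ contains a lattice of rank $\dim Z(L_x)$ with finite index.
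\end{proof}

\subsection{Local expansions and constructibility}

Say that $\cF$ has \emph{depth at most $n$} if $\wh\cF$ is supported on $\frg_{\ge-n}$. This holds for the objects of $\CS_{(M,\la)}$ and their extensions as soon as $n\ge\max(0,-\val\la)$.

\begin{theorem}\label{th:lce}
Let $n\in\ZZ$ and let $\cF$ have depth at most $n$. Let $\gamma\in\frg$ be semisimple with centralizer $H$, and assume $\val\alpha(\gamma)\le n$ for all roots $\alpha$ outside $H$. Then the pullback of $\cF$ to $\frh_{>0}$ along $A\mapsto\gamma+t^nA$ is isomorphic to
\begin{equation*}
\bigoplus_{\eta\in\Xi(H,0)}V_\eta\otimes_{\HH_\eta}\cK_\eta
\end{equation*}
for unique torsion dg modules $V_\eta$, where the data $\eta$ are taken for the group $H$. If $\cF$ is admissible, the pullback is a finite successive extension of shifts of sheaves $\cK_{\eta,V}$.
\end{theorem}

\begin{proof}
The pair $(H,t^{-n}\gamma)$ is a polar datum. The pullback of $\cF$ under multiplication by $t^n$ has Fourier transform supported on $\frg_{\ge0}$. Now apply Proposition \ref{p:main} and Theorem \ref{th:blocks}. The last assertion follows from Lemma \ref{l:coeff}(2) and Theorem \ref{th:adm} for $H$.
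\end{proof}

By base change, the stalk of $\cK_\eta$ at $A$ is the homology of an affine Springer fiber of $H$, with coefficients given by the cuspidal sheaf. The theorem thus expresses the stalks of a character sheaf of any depth near $\gamma$ through ordinary affine Springer fibers.

\begin{cor}\label{c:constr}
Let $\cF$ have depth at most $n$. Let $T$ be a maximal torus, let $x\in\frB(T)$, and let $U\subset L\frt$ be the set of $Y$ with $\val\alpha(Y)\le n$ for all roots $\alpha$.
\begin{enumerate}
\item $\cF$ is constant on $Y+\frg_{x,>n}$ for every point $Y\in U$.
\item If $\cF$ is admissible and $\La\supset\frg_{x,>n}$ is a lattice, then $\cF|_{U\cap\La}$ is the pullback of a bounded constructible complex on $(U\cap\La)/\frt_{>n}$.
\end{enumerate}
In particular, $\cS_{\xi,V}$ and $\wt\cS_{\xi,V}$ are constructible on every root valuation stratum, and so is $\cS_\xi$ when $\Ga_\xi$ is finite. For every $\xi$, the regular semisimple stalks of $\cS_\xi$ are perfect over $\Ql[\Ga_\xi,\natural]$.
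\end{cor}

\begin{proof}
For a torus there is only one datum $\eta$, and the sheaf underlying $\cK_\eta$ is constant on $\frt_{>0}$. So $\cF$ is constant on $Y+\frt_{>n}$ by Theorem \ref{th:lce}. Lemma \ref{l:coeff}(2) gives (1).

By (1), the map from the pullback of $\cF_{\La/\frg_{x,>n}}$ to $\cF|_\La$ is an isomorphism on each coset $Y+\frt_{>n}$ in $U\cap\La$. All coefficients of its cone on $U\cap\La$ therefore vanish, which gives (2). Up to conjugation, each root valuation stratum is covered by some $U\cap\La$ with $n$ large. The remaining assertions follow from Theorem \ref{th:adm}.
\end{proof}

\subsection{Frobenius traces}

Let $k=\overline\FF_q$. Assume that $G$ and the invariant form are defined over $F_0=\FF_q\lr{t}$.

\sss{The distribution of an admissible sheaf}
Let $\cF$ be admissible, with a Weil structure. For a coset defined over $\FF_q$, put
\begin{equation*}
\Theta_\cF(1_{X+\La})=\vol(\La)\,\Tr(\Fr,\cF(X+\La)^\vee).
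\end{equation*}
The Grothendieck trace formula for the Verdier duals of the $\cF_{\La/\La'}$ shows that this is additive under subdivision of cosets. So $\Theta_\cF$ is an invariant distribution on $\frg(F_0)$.

By \eqref{eq:FT}, $\Theta_{\wh\cF}$ is a fixed nonzero multiple of the Fourier transform of $\Theta_\cF$. Because of the duality, the latter is taken with the inverse additive character. If $\cF$ has bounded depth, Corollary \ref{c:constr}(1) shows that $\Theta_\cF$ is given on regular semisimple elements by the function $Y\mapsto\Tr(\Fr,\cF_Y^\vee)$.

\sss{Regular semisimple orbits}
Let $X\in\frg(F_0)$ be regular semisimple, with centralizer $T$. A stable conjugate $X'=\Ad(g)X$, $g\in G(F)$, has an invariant $\inv(X,X')$, the class of $g^{-1}\Fr(g)$ in the coinvariants $\pi_0(LT)_{\Fr}$. Let $\mu_{X'}$ be its orbital integral, with the measures on the centralizers matched.

Let $\kappa$ be a character of $\pi_0(LT)_{\Fr}$. For large $n$, the pair $(T,t^{-n}X)$ is a polar datum. On $X+\frt_{>n}$ there is a delta sheaf, whose coefficients on the cosets containing $X$ are one-dimensional and whose other coefficients vanish. Let $LT$ act on it through $\kappa^{\pm1}$. We fix the sign so that the associated rank one sheaf on $B\pi_0(LT)$ has dual trace function $\kappa$. By Theorem \ref{th:descent} this defines a Weil sheaf $\delta_{X,\kappa}$ supported on the orbit of $X$.

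\begin{theorem}\label{th:trace}
The sheaf $\wh\delta_{X,\kappa}$ is admissible. There is a constant $c\ne0$ such that for every regular semisimple $Y\in\frg(F_0)$,
\begin{equation*}
\Tr\big(\Fr,(\wh\delta_{X,\kappa})_Y^\vee\big)=c\sum_{X'}\kappa(\inv(X,X'))\,\wh\mu_{X'}(Y).
\end{equation*}
The sum is over the $G(F_0)$-orbits in the stable class of $X$.
\end{theorem}

\begin{proof}
Admissibility follows from Theorem \ref{th:adm}(1), after scaling. The distribution $\Theta$ of $\delta_{X,\kappa}$ is invariant and supported on the stable class of $X$. That class is a finite union of closed orbits, so $\Theta=\sum c_{X'}\mu_{X'}$.

Let $T'$ be the centralizer of $X'$. Choose $x'\in\frB(T')$ fixed by Frobenius, and put $\La=\frg_{x',>n}$ with $n$ large. By Lemma \ref{l:coeff}(2), $\delta_{X,\kappa}(X'+\La)$ can be computed on $X'+\frt'_{>n}$. Conjugation by $g$ identifies it with the one-dimensional coefficient at $X$, with Frobenius twisted by $g^{-1}\Fr(g)$. So
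\begin{equation*}
\Theta(1_{X'+\La})=c_n\vol(\La)\,\kappa(\inv(X,X')),
\end{equation*}
with $c_n\ne0$ independent of $X'$.

For large $n$ the coset meets no other orbit in the stable class. The lattice $\La$ is the sum of $\frt'_{>n}$ and a lattice in the tangent space of the orbit. The implicit function theorem gives
\begin{equation*}
\mu_{X'}(1_{X'+\La})=\frac{\vol(\La)}{|\det(\ad X|\frg/\frt)|\,\vol(\frt_{>n})}.
\end{equation*}
Thus $c_{X'}$ is a fixed nonzero multiple of $\kappa(\inv(X,X'))$. Now take Fourier transforms.
\end{proof}

The characters $\kappa$ separate the orbits in a stable class. So each $\wh\mu_X$ is a linear combination of these trace functions, at elliptic and non-elliptic elements alike.

\subsection{Examples}

\begin{exam}[Epipelagic data]
Let $\xi$ refine a toral polar datum $(T,\la)$ with $T$ anisotropic, for instance an epipelagic datum as in \cite[\S3.6]{NY}. Then $\HH_\xi$ is the group algebra of the finite abelian group $\pi_0(LT)$. The block is semisimple, and $\cS_\xi$ is the direct sum of the $\cS_{\xi,\kappa}$ over the characters $\kappa$ of this group. It is constructible by Corollary \ref{c:constr}.
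\end{exam}

\begin{exam}[The case of $\SL_2$]
Let $G=\SL_2$ and $p\ne2$. The fibers of $\chi$ are of three kinds.
\begin{enumerate}
\item A split regular fiber carries one block, with algebra $\Ql[z^{\pm1}]\otimes\Ql[y]$, where $y$ has degree $2$.
\item A nonsplit regular fiber carries one block, with algebra $\Ql[\ZZ/2\ZZ]$.
\item The nilpotent fiber carries three blocks. The principal one has algebra $\Ql[W_{\mathrm{aff}}]\ltimes\Ql[y]$. The other two have algebra $\Ql$, and they come from the cuspidal sheaves at the two vertices of an alcove.
\end{enumerate}
\end{exam}

\end{document}
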